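\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\FSW}{\mathrm{FSW}}
\newcommand{\del}{\partial}
\newcommand{\fs}{\mathfrak{s}}

\title{On infinitely generated homology of moduli spaces of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact smooth $4$-manifolds $V$, homotopy equivalent to $S^2$, such that $H_k(B\Diff(V);\Q)$ is infinite-dimensional for every $k\geq1$.
Diffeomorphisms are free to move the boundary, and our classes vanish in the homology of $B\Homeo(V)$.
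The proof uses invertible cobordisms, following Konno, Mallick and Taniguchi, to combine Seiberg--Witten classes with a Kontsevich class and to pass from relative to absolute moduli spaces.
\end{abstract}

\maketitle

\section{Main results}
\label{sec:main}

Let $V$ be a compact smooth manifold.
We write $\Diff(V)$ and $\Homeo(V)$ for its diffeomorphism and homeomorphism groups, and add a subscript $\del$ for the subgroups that fix a neighborhood of $\del V$ pointwise.
The classifying space $B\Diff(V)$ is the moduli space of manifolds diffeomorphic to $V$.
Extending the terminology of \cite{KMT}, we call a homology class \emph{absolutely exotic} if it is a non-zero element of
\[
\mathcal{E}_k(V)=\ker\bigl(H_k(B\Diff(V);\Q)\to H_k(B\Homeo(V);\Q)\bigr).
\]

Outside dimension $4$, moduli spaces obey strong finiteness theorems.
For example, their homology is finitely generated in each degree for closed manifolds of even dimension at least $6$ with finite fundamental group \cite{BKK}; see also \cite{Ku}, and \cite{BBS} for dimension $3$.
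In dimension $4$, building on work of Ruberman \cite{Ru98,Ru99}, Baraglia \cite{Ba} and Konno \cite{Ko} found simply connected manifolds whose mapping class groups are not finitely generated.
Konno also constructed, for each $k\geq1$, a simply connected closed $4$-manifold $X$ with $H_k(B\Diff(X);\Z)$ infinitely generated, and Auckly--Ruberman \cite{AuR} obtained related infinite rank results, including ones for homotopy groups.
These constructions use $k$ summands $S^2\times S^2$ to produce a class of degree $k$, so the manifold grows with the degree.
They leave open whether finite generation can fail in infinitely many degrees for a single compact simply connected $4$-manifold.

We show that it can fail in all positive degrees at once, already when $b_2=1$:

\begin{thm}
\label{thm:all}
There exist infinitely many compact smooth $4$-manifolds $V$, each homotopy equivalent to $S^2$, such that $\mathcal{E}_k(V)$ is infinite-dimensional for every $k\geq1$.
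\end{thm}

The boundaries of our examples are hyperbolic and pairwise non-homeomorphic.

The proof rests on an idea of Konno--Mallick--Taniguchi \cite{KMT}.
Extending diffeomorphisms by the identity across an invertible cobordism loses no information, and the Akbulut--Ruberman cobordism \cite{AR} ends in a $3$-manifold with no essential families of diffeomorphisms near the identity.
In this way they turn relatively exotic elements of homotopy groups into absolutely exotic ones.
For homology we need the following stronger form of their result:

\begin{thm}
\label{thm:retract}
Let $W$ be a compact, connected, oriented smooth $4$-manifold with non-empty connected boundary.
Then $W$ is a codimension-$0$ submanifold of a compact smooth $4$-manifold $V$, homotopy equivalent to $W$, for which extension by the identity
\[
B\Diff_\del(W)\to B\Diff(V)
\]
has a left homotopy inverse.
There are infinitely many such $V$, with pairwise non-homeomorphic hyperbolic boundaries.
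\end{thm}

The other main ingredient is an infinite rank statement in degree one for a very small manifold.
Let $\Z^\infty$ denote the free abelian group of countably infinite rank.

\begin{thm}
\label{thm:local}
The manifold $X=K3\#(S^2\times S^2)$ contains a compact codimension-$0$ submanifold $W_0$, homotopy equivalent to $S^2$, such that the image of $\pi_0(\Diff_\del(W_0))$ in $\pi_0(\Diff(X))$ surjects onto $\Z^\infty$.
Moreover, $W_0$ embeds smoothly in a homotopy $4$-sphere.
\end{thm}

The last assertion is what gives access to high degrees.
It says that the complement of a ball in $W_0$ is an invertible cobordism, up to connected sum with a homotopy sphere.
Consequently Watanabe's family of $4$-balls over $S^2$ \cite{Wa} survives in $W_0$, where it is detected by a cohomology class of degree $2$.
We multiply the powers of this class with Seiberg--Witten classes.

\begin{rem}
Krushkal--Mukherjee--Powell--Warren \cite{KMPW} localized groups of exotic diffeomorphisms of any finite rank to compact contractible submanifolds.
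Konno--Mallick \cite{KM} showed that the known infinitely generated groups detected by Seiberg--Witten theory cannot be localized to rational homology balls.
By Theorem~\ref{thm:local}, a single homology class is enough to support infinite rank.
\end{rem}

In degree one, the contrast with the topological category is as follows:

\begin{cor}
\label{cor:mcg}
There exists a compact smooth $4$-manifold $V$, homotopy equivalent to $S^2$, such that $\pi_0(\Homeo(V))$ is trivial and $\pi_0(\Diff(V))$ surjects onto $\Z^\infty$.
\end{cor}

Theorems~\ref{thm:retract} and~\ref{thm:local} are proved in Sections~\ref{sec:cob} and~\ref{sec:cork}, and the remaining statements in Section~\ref{sec:higher}.
We do not obtain closed or contractible examples; see Remark~\ref{rem:limits}.

\section{Invertible cobordisms to asymmetric 3-manifolds}
\label{sec:cob}

An oriented cobordism $R$ from $M$ to $N$ is \emph{invertible} if some cobordism $R'$ from $N$ to $M$ satisfies $R\cup_NR'\cong M\times[0,1]$.
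This diffeomorphism can always be adjusted to be the identity on the incoming copy of $M$.

For the manifolds $V$ used in \cite{KMT}, the map $B\Diff_\del(V)\to B\Diff(V)$ is equivalent to a covering.
It may have infinitely many sheets, so it need not be injective on homology.
We remove the deck group by attaching a second invertible cobordism.
Invertible homology cobordisms to hyperbolic manifolds go back to Ruberman \cite{Ru90}, and the use of short geodesics to control isometries is as in Kojima \cite{Koj}.

\begin{thm}
\label{thm:rigid}
Let $W$ be as in Theorem~\ref{thm:retract}.
For infinitely many closed hyperbolic $3$-manifolds $N$, there is an invertible homology cobordism $R$ from $\del W$ to $N$ such that $V=W\cup R$ has the following properties:
\begin{itemize}
\item $V$ has the homotopy type of $W$.
\item $\Diff(N)$ is weakly contractible.
\item The inclusion $\Diff_\del(V)\to\Diff(V)$ is a weak homotopy equivalence.
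\end{itemize}
\end{thm}

\begin{proof}
Akbulut--Ruberman \cite[Proof of Theorem A]{AR} give an invertible homology cobordism $R_1$ from $\del W$ to a Haken manifold $M$, with $W\cup R_1$ homotopy equivalent to $W$.
The manifold $M$ is a union of hyperbolic pieces along incompressible tori, and $\pi_0(\Diff(M))$ is a free abelian group generated by twists along these tori.

We first claim that $M'=M\#(S^1\times S^2)$ has no non-trivial diffeomorphism of finite order.
This holds for $M$ itself.
Indeed, a finite order diffeomorphism of $M$ is isotopic to the identity, because $\pi_0(\Diff(M))$ is torsion-free.
As $M$ is aspherical with centerless fundamental group, Borel's theorem \cite{CR} says that it equals the identity.
Now let $g$ be a finite order diffeomorphism of $M'$.
By the equivariant sphere theorem \cite{MY}, there is a $g$-invariant system of disjoint spheres whose complementary pieces become irreducible after capping off.
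Exactly one capped piece is $M$, and the others are $3$-spheres.
Thus $g$ preserves that piece, and extends over the caps to a finite order diffeomorphism of $M$.
So $g$ is the identity on an open set, and hence everywhere.

By Myers \cite[Theorem~1.1]{My}, every knot in a closed oriented $3$-manifold is homotopic to one with hyperbolic complement.
Choose such a knot $\gamma\subset M'$ homotopic to $S^1\times\{\mathrm{pt}\}$.
Let $E$ be its exterior, $\mu$ its meridian, and $\lambda$ a longitude.
Form a cobordism $R_2$ from $M\times[0,1]$ by attaching a $1$-handle, which changes the outgoing boundary to $M'$, and then a $2$-handle along $\gamma$ with framing $n\mu+\lambda$.
Denote the outgoing boundary by $N$.
The inclusion $M\to R_2$ is a homotopy equivalence.

Mazur's argument \cite{Maz} shows that $R_2$ is invertible.
In $R_2\times[0,1]$, the attaching circle of the $2$-handle lies in a $4$-manifold, where homotopic circles are isotopic.
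The two handles therefore cancel, for any framing.
Looking at the boundary, we find $R_2\cup_N(-R_2)\cong M\times[0,1]$ relative to both ends.
Hence $R=R_1\cup R_2$ is an invertible homology cobordism, and $V=W\cup R$ is homotopy equivalent to $W$.

By Thurston's Dehn surgery theorem \cite{Th}, $N$ is hyperbolic for large $n$, and the core of the surgery solid torus is its unique shortest closed geodesic.
The length of this geodesic tends to zero, so infinitely many manifolds $N$ occur.
An isometry $g$ of $N$ preserves a tube around the core.
It thus restricts to a finite order diffeomorphism of $E$ preserving the slope $n\mu+\lambda$.
By Mostow--Prasad rigidity, diffeomorphisms of $E$ induce only finitely many automorphisms of $H_1(\del E)$, and each one other than $\pm1$ preserves at most two slopes.
So for large $n$, the map $g$ acts on the flat torus $\del E$ by an isometry with linear part $\pm1$.
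It then extends over the solid torus with meridian $\mu$ to a finite order diffeomorphism of $M'$.
By the claim, $g$ is the identity.

Gabai \cite{Ga} proved that the diffeomorphism group of a closed hyperbolic $3$-manifold is homotopy equivalent to its isometry group.
Hence $\Diff(N)$ is weakly contractible.
The last property follows from the restriction fibration $\Diff(V)\to\Diff(N)$, whose fiber is weakly equivalent to $\Diff_\del(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Take $V=W\cup R$ from Theorem~\ref{thm:rigid}, and let $R'$ be an inverse of $R$.
Then $V\cup R'$ is $W$ with a collar attached, so the composite
\[
B\Diff_\del(W)\to B\Diff_\del(V)\to B\Diff_\del(V\cup R')
\]
is a homotopy equivalence.
The map from the middle space to $B\Diff(V)$ is also a homotopy equivalence, and the theorem follows.
\end{proof}

\section{From one cork to infinitely many}
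\label{sec:cork}

To prove Theorem~\ref{thm:local}, we start from one diffeomorphism with contractible support and re-embed that support in infinitely many ways.
The new embeddings come from knot surgeries that leave the ambient manifold unchanged.
Akbulut--Yasui \cite{AY} used knot surgery in a similar spirit to knot corks.

Represent a knot $K$ by a properly embedded arc $a_K\subset B^3$ joining the poles, and parametrize a tubular neighborhood $\nu(a_K)$ using the zero framing.
We take these data to be standard near the poles.
The closure $E_K$ of $B^3\setminus\nu(a_K)$ is the exterior of $K$.
The parametrizations identify $\del E_K$ with $\del E_O$, where $O$ is the unknot, matching meridians and longitudes.

A \emph{framed torus} in a $4$-manifold $Z$ is an embedding of $S^1\times E_O\cong T^2\times D^2$ in its interior.
Replacing it by $S^1\times E_K$ gives a Fintushel--Stern knot surgery $Z_K$.
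We write $T$ for the product of $S^1$ with the equator of $\del B^3$.
This is a parallel copy of the core torus, and it lies in both $Z$ and $Z_K$.
Fix a closed arc $A\subset S^1$ and put
\[
U_K=(S^1\times E_K)\cup(A\times B^3)\subset S^1\times B^3.
\]
Thus $U_K$ is $S^1\times E_K$ with a $2$-handle attached along a meridian of $K$ with the product framing.
The manifold $U_O$ is $S^2\times D^2$ with a $1$-handle attached, and $[T]$ generates $H_2(U_O)$.
We call a framed torus \emph{compressible} if it extends to an embedding of $U_O$ in the interior of $Z$.

The next two lemmas give a local form of the fact that knot surgery is undone by one stabilization, due to Akbulut \cite{Ak} and Auckly \cite{Au}; see also Baykur \cite{Bay}.

\begin{lem}
\label{lem:undo}
For a compressible framed torus in $Z$ and any knot $K$, there is a diffeomorphism $Z_K\to Z$ that is the identity outside the interior of $U_K$.
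In particular, it fixes $T$.
\end{lem}

\begin{proof}
The manifold $U_K$ is the exterior of the framed arc $\{\mathrm{pt}\}\times a_K$ in $S^1\times B^3$.
A crossing change of $a_K$ can be realized by an isotopy in $S^1\times B^3$, and it changes the writhe by $\pm2$.
So this framed arc is isotopic, relative to its ends, to $\{\mathrm{pt}\}\times a_O$ with an even framing.
Since $\pi_1(SO(3))=\Z/2$, that framing is homotopic to the zero framing.
Isotopy extension now gives a diffeomorphism $U_K\to U_O$ that is the identity near the boundary.
\end{proof}

Let $N(2)\subset K3$ be the Gompf nucleus, a neighborhood of a cusp fiber and a section of an elliptic fibration.
It is spin and simply connected, and the complement of a regular fiber in it is also simply connected.

\begin{lem}
\label{lem:compress}
A suitably framed regular fiber of $N(2)$ is compressible in $N(2)\#(S^2\times S^2)$.
\end{lem}

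\begin{proof}
Let $T^3$ be the boundary of a neighborhood of the fiber, and let $a,b,m$ be a basis of $H_1(T^3)$ with $m$ the meridian.
The spin structure of $N(2)$ differs on $T^3$ from the translation-invariant one by a class $\eta\in H^1(T^3;\Z/2)$.
A linear circle $c\subset T^3$, with its translation-invariant framing, inherits the bounding spin structure exactly when $\eta(c)=1$.
In particular $\eta(m)=1$, so we may choose $c\in\{a,a+m\}$ with $\eta(c)=1$.
Frame the fiber so that $c$ is the meridian of $O$ in $S^1\times E_O$.

Push $c$ out of $S^1\times E_O$ and perform surgery on the resulting framed circle.
The surgery supplies a $2$-handle attached along $c$ with the product framing, so the fiber becomes compressible.
The circle is null-homotopic in the complement of $S^1\times E_O$.
Hence the surgery is a connected sum, away from the framed torus, with an $S^2$-bundle over $S^2$.
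The result is spin by the choice of $c$, so this bundle is trivial.
\end{proof}

We next recall the $1$-parameter Seiberg--Witten invariant, following \cite[Section~2]{Ba}.
Let $Z$ be closed, oriented and simply connected with $b^+(Z)\geq3$, and let $\fs$ be a spin$^c$ structure of formal dimension $-1$.
An orientation-preserving diffeomorphism $f$ that preserves $\fs$ has an invariant $\FSW(Z,\fs,f)\in\Z/2$, with the following properties.
\begin{enumerate}
\item[(F1)] It depends only on the isotopy class of $f$, is additive under composition, and is natural under orientation-preserving diffeomorphisms.
\item[(F2)] On the group of mapping classes acting trivially on $H_2(Z)$, it lifts to a homomorphism to $\Z$. For a fixed mapping class, these lifts vanish for all but finitely many $\fs$.
\item[(F3)] (Baraglia--Konno \cite{BK}.) Let $Z=Z'\#(S^2\times S^2)$, and let $\fs$ be the sum of a spin$^c$ structure $\fs'$ on $Z'$ and the spin structure on $S^2\times S^2$. Suppose that $\rho$ is supported in the punctured $S^2\times S^2$ and reverses the orientation of $H^+(S^2\times S^2)$. Then $\FSW(Z,\fs,\rho)\equiv\SW(Z',\fs')\pmod 2$.
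\end{enumerate}

We prove Theorem~\ref{thm:local} in the following more precise form.

\begin{prop}
\label{prop:local}
In $X=K3\#(S^2\times S^2)$ there are a ball $B$ and a compact codimension-$0$ submanifold $W_0\subset X\setminus B$ with connected boundary, together with diffeomorphisms $f_n\in\Diff_\del(W_0)$ and distinct spin$^c$ structures $\fs_n$ on $X$ of formal dimension $-1$, for $n\geq1$, such that:
\begin{enumerate}
\item $W_0$ is homotopy equivalent to $S^2$, and a generator of $H_2(W_0)$ has square zero and is primitive in $H_2(X)$.
\item $W_0$ embeds smoothly in a homotopy $4$-sphere.
\item Each $f_n$ is supported in the interior of a compact contractible codimension-$0$ submanifold $C_n\subset W_0$.
\item $\FSW(X\#\Sigma,\fs_n,f_n)=1$ for every homotopy $4$-sphere $\Sigma$, where the sum is taken at $B$.
\end{enumerate}
\end{prop}

\begin{proof}
The $K3$ surface contains disjoint copies $N_1,N_2$ of $N(2)$ \cite{GM}.
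Form $X$ by a connected sum at a point of $N_1$ away from its section and a chosen regular fiber, and put $Z_1=N_1\#(S^2\times S^2)\subset X$.
Joining $N_2$ to the punctured $S^2\times S^2$ along an arc gives a copy $Z_2\subset X$ of $N_2\#(S^2\times S^2)$ that misses a neighborhood of that fiber.
Choose $B$ disjoint from $Z_1\cup Z_2$.

Lemma~\ref{lem:compress} gives framed fibers in $N_i$, with parallel tori $T_i$, that extend to copies $U_i\subset Z_i$ of $U_O$.
The submanifolds $U_1$ and $U_2$ may intersect, but each misses the other's framed torus.
Let $J$ be the trefoil and $K_n$ the $(2,2n+1)$-torus knot.

\smallskip
\noindent\emph{Step 1: one diffeomorphism with contractible support.}
This step is a relative version of a construction in \cite{Ru98,BK,KMPW}.
Let $P$ be the diagonal sphere in the punctured $S^2\times S^2$, which has square $2$.
Let $\rho$ be the Dehn twist about $P$, supported near $P$ and sending $[P]$ to $-[P]$.
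Lemma~\ref{lem:undo} gives a diffeomorphism $\varphi\colon(Z_1)_J\to Z_1$.
Both $P$ and $\rho$ make sense in its source as well as its target, and we put
\[
g=(\varphi\rho\varphi^{-1})\circ\rho^{-1}\in\Diff_\del(Z_1).
\]

We claim that $\varphi(P)$ is homologous to $P$.
Let $\sigma$ be the section of $N_1$.
Replacing its intersection with the framed torus by a Seifert surface of $J$ gives a closed surface $\sigma_J\subset(Z_1)_J$ disjoint from $P$.
Outside $U_1$, the surfaces $\varphi(P)$ and $\varphi(\sigma_J)$ agree with $P$ and $\sigma$.
Hence, for some integers $p$ and $q$,
\[
[\varphi(P)]=[P]+p[T_1],\qquad[\varphi(\sigma_J)]=[\sigma]+q[T_1].
\]
These classes have intersection number $\pm p$, so $p=0$.

Each of $P$ and $\varphi(P)$ has a geometrically dual sphere of square zero.
So their complements are simply connected and their class is not characteristic.
By Auckly--Kim--Melvin--Ruberman--Schwartz \cite{AKMRS}, two such homologous spheres become isotopic after one connected sum with $S^2\times S^2$.
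(Their argument produces a common dual sphere in the interior and applies Gabai's light bulb theorem, so the boundary plays no role.)
Therefore $g$ becomes isotopic to the identity, relative to the boundary, after one stabilization.

The cork theorem for diffeomorphisms \cite[Theorem~1.1 and the paragraph following it]{KMPW} applies to any such diffeomorphism of a compact simply connected $4$-manifold.
It says that $g$ is isotopic, relative to the boundary, to a diffeomorphism $h$ supported in a compact contractible submanifold $C\subset Z_1$ built from handles of index at most $2$.
We may assume that $C$ lies in the interior of $Z_1$ and that $h$ is the identity near $\del C$.

Since $C$ misses $N_2$, it can meet $U_2$ only in the $2$-handle of $U_2$.
Move $C$ and $h$ by an isotopy of $Z_1$ so that the $0$- and $1$-handles of $C$ miss the core of that handle, and the cores of the $2$-handles of $C$ are transverse to it.
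After making the handles thin, $C\cap U_2$ consists of finitely many balls, each a plumbing region between two $2$-handles.

\smallskip
\noindent\emph{Step 2: infinitely many diffeomorphisms.}
For knots $L$ and $K$, let $X_{L,K}$ be the result of knot surgery using $L$ on the first framed torus and $K$ on the second.
Thus $X_{L,K}=K3_{L,K}\#(S^2\times S^2)$.
Extending $\varphi$ by the identity, and applying Lemma~\ref{lem:undo} to $U_2$, we get diffeomorphisms
\[
X_{J,K_n}\xrightarrow{\ \varphi\ }X_{O,K_n}\xrightarrow{\ \psi_n\ }X,
\]
both of which fix $T_1$ and $T_2$.
Since $Z_1\subset X_{O,K_n}$, we can define
\[
f_n=\psi_nh\psi_n^{-1},\qquad C_n=\psi_n(C).
\]
Then $f_n$ is supported in $C_n$, and every $C_n$ lies in the fixed compact set $C\cup U_2$.

On each of the three manifolds, let $\fs_n$ be the spin$^c$ structure whose first Chern class is dual to $2[T_1]+2n[T_2]$.
These structures have formal dimension $-1$, are distinct for distinct $n$, and are respected by $\varphi$, $\psi_n$ and $\rho$.
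Connected sum with a homotopy sphere does not change the ordinary Seiberg--Witten invariants \cite{KoMT}.
So (F1) and (F3) give, modulo $2$,
\begin{align*}
\FSW(X\#\Sigma,\fs_n,f_n)
&=\FSW(X_{O,K_n}\#\Sigma,\fs_n,g)\\
&=\FSW(X_{J,K_n}\#\Sigma,\fs_n,\rho)+\FSW(X_{O,K_n}\#\Sigma,\fs_n,\rho)\\
&=\SW(K3_{J,K_n},\fs_n)+\SW(K3_{O,K_n},\fs_n).
\end{align*}
The knot surgery formula \cite{FS} holds for any framing of the fibers.
It says that $\SW(K3_{L,K},\fs_n)$ is, up to sign, the coefficient of $t_1t_2^n$ in the product $\Delta_L(t_1)\Delta_K(t_2)$ of symmetrized Alexander polynomials.
This coefficient is $\pm1$ for $(J,K_n)$ and $0$ for $(O,K_n)$.
This proves (4).

\smallskip
\noindent\emph{Step 3: engulfing.}
Let $A_0=C\cup U_2$, with the two pieces joined by a $1$-handle in $X\setminus B$ if they are disjoint.
Since $C$ and the components of $C\cap U_2$ are contractible, $A_0$ is homotopy equivalent to a wedge of one $2$-sphere and some circles, and $[T_2]$ generates $H_2(A_0)$.
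The part of a $2$-handle of $C$ outside $U_2$ is a thickened planar surface, which can be attached as $1$-handles and one $2$-handle.
So $A_0$ is obtained from $S^2\times D^2\subset U_2$ by attaching handles of index at most $2$.

We now kill the circles as in the proof of the cork theorem \cite{CFHS,Mat}.
Choose a handle decomposition of $X\setminus\operatorname{int}B$ relative to $A_0$ with no $0$-handles, and let $A_1$ be the union of $A_0$ and the $1$-handles.
Then $\pi_1(A_1)$ is free, say on $x_1,\dots,x_r$, and it is normally generated by the attaching circles of the $2$-handles.
Also, $\del A_1$ is connected and $\pi_1(\del A_1)\to\pi_1(A_1)$ is onto, because $A_1$ has only handles of index at most $2$.

Introduce $r$ cancelling pairs of $2$- and $3$-handles.
Sliding a new $2$-handle over an old one multiplies its attaching class by a conjugate of the old attaching class or its inverse, and the conjugating element can be chosen freely.
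We can therefore arrange that the new $2$-handles are attached along $x_1,\dots,x_r$.
Let $W_0$ be their union with $A_1$.
It is simply connected and has the homology of $S^2$, with generator $[T_2]$.
This class has square zero and pairs to $\pm1$ with the section of $N_2$.
This proves (1) and (3).

\smallskip
\noindent\emph{Step 4: the homotopy sphere.}
Let $W_0'$ be obtained from $W_0$ by replacing $S^2\times D^2$, shrunk into the interior, with $D^3\times S^1$.
The closure of $W_0\setminus(S^2\times D^2)$ is built from $\del W_0$ by attaching handles of index at least $2$.
Hence $\pi_1(\del W_0)\to\pi_1(W_0')$ is onto.
The closed manifold $W_0\cup_\del(-W_0')$ is therefore simply connected.
Its Euler characteristic is $2+0=2$, so it is a homotopy sphere.
This proves (2).
\end{proof}

To apply (F2), we use the following observation.

\begin{lem}
\label{lem:torelli}
Let $W$ be a compact codimension-$0$ submanifold of a closed simply connected $4$-manifold $Z$.
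If $W$ is homotopy equivalent to $S^2$ and has zero intersection form, then $\Diff_\del(W)$ acts trivially on $H_2(Z)$.
\end{lem}

\begin{proof}
Let $t\in H_2(Z)$ be the image of a generator of $H_2(W)$, and let $f\in\Diff_\del(W)$.
The map $f_*-1$ factors through a homomorphism $H_2(W,\del W)\to H_2(W)$, so $f_*x=x+m(x\cdot t)t$ for some integer $m$.
Comparing squares gives $2m(x\cdot t)^2=0$ for all $x$.
Hence $f_*x=x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:torelli} and (F2), the invariants for the structures $\fs_n$ define a homomorphism from the image of $\pi_0(\Diff_\del(W_0))$ to $\bigoplus_{n\geq1}\Z$.
By Proposition~\ref{prop:local} with $\Sigma=S^4$, the $n$-th coordinate of the image of $f_n$ is odd.
The image of the homomorphism is thus not finitely generated, and so it is isomorphic to $\Z^\infty$.
\end{proof}

\section{Higher homology groups}
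\label{sec:higher}

It remains to pass from degree one to all degrees.
Let $D$ be a homotopy $4$-ball, by which we mean a compact contractible smooth $4$-manifold with boundary $S^3$.
By Freedman \cite{Fr}, it is homeomorphic to $D^4$ relative to the boundary.
By the Alexander trick, a smooth $D$-bundle with trivialized boundary is then topologically trivial in an essentially unique way.
Its vertical tangent bundle is a family of vector bundle structures on the tangent microbundle of $D^4$, standard near the boundary.
This defines the smoothing theory map
\[
\Phi_D\colon B\Diff_\del(D)\to\Omega^4(\Top(4)/O(4)),
\]
which takes fiberwise boundary sums to loop sums.

Watanabe \cite{Wa} constructed an element $w\in\pi_2(B\Diff_\del(D^4))$ on which a Kontsevich configuration space integral is non-zero.
Lin--Xie \cite{LX} proved that this integral depends only on the vector bundle structure on the vertical tangent microbundle.
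Together, their results say that
\begin{equation}
\label{eq:WLX}
(\Phi_{D^4})_*(w)\ \text{has infinite order in}\ \pi_2\bigl(\Omega^4(\Top(4)/O(4))\bigr).
\end{equation}
If $W$ is a connected oriented $4$-manifold, we also write $w$ for the image of this element under an orientation-preserving embedding $D^4\hookrightarrow\operatorname{int}W$.
Any two such embeddings are isotopic.

\begin{lem}
\label{lem:zeta}
If a compact connected oriented $4$-manifold $W$ embeds smoothly in a homotopy $4$-ball, then there is a class $\zeta\in H^2(B\Diff_\del(W);\Q)$ with $\langle\zeta,w\rangle=1$.
\end{lem}

\begin{proof}
Take $D^4\subset W\subset D$ with $D$ a homotopy ball, and consider
\[
B\Diff_\del(D^4)\to B\Diff_\del(W)\to B\Diff_\del(D)\xrightarrow{\Phi_D}\Omega^4(\Top(4)/O(4)).
\]
Under $D\cong D\natural D^4$, the composite of the first two maps is boundary sum with the trivial $D$-bundle.
So the whole composite is homotopic to $\Phi_{D^4}$ followed by a translation of the loop space.
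Translations are homotopy equivalences, so the image of $w$ has infinite order by \eqref{eq:WLX}.
The rational Hurewicz map of a component of a loop space is injective.
Hence some rational cohomology class takes the value $1$ on this image, and we let $\zeta$ be its pullback.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $W_0$, $f_n$, $C_n$ and $\fs_n$ from Proposition~\ref{prop:local}, and let $\Sigma$ be a homotopy sphere containing $W_0$.
Let $(C',f')$ be a separate copy of $(C_1,f_1)$, and set
\[
W=W_0\natural C'.
\]
This manifold is homotopy equivalent to $S^2$, has zero intersection form, and has connected boundary.

Each of $W_0$ and $C'$ embeds in both $X\setminus B$ and $\Sigma$.
We use three resulting embeddings of $W$ to define cohomology classes of $B\Diff_\del(W)$.
\begin{itemize}
\item Embed $W$ in $X\#\Sigma$ with $W_0\subset X$ and $C'\subset\Sigma$. By Lemma~\ref{lem:torelli} and (F2), each $\fs_n$ gives a class $u_n\in H^1(B\Diff_\del(W);\Z)$. The integer $u_n(f_n)$ is odd, and on any fixed mapping class almost all $u_n$ vanish.
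\item Embed $W$ in $X\#\Sigma$ with $C'=C_1\subset X$ and $W_0\subset\Sigma$. In the same way, $\fs_1$ gives a class $v\in H^1(B\Diff_\del(W);\Z)$ with $v(f')$ odd.
\item Embed $W$ in a punctured $\Sigma\#\Sigma$. Lemma~\ref{lem:zeta} gives a class $\zeta$ with $\langle\zeta,w\rangle=1$.
\end{itemize}
Choose inductively an infinite set $I$ of positive integers such that
\begin{equation}
\label{eq:triangular}
u_m(f')=0\ \text{ for all } m\in I,\qquad u_m(f_n)=0\ \text{ for all } m,n\in I \text{ with } m>n.
\end{equation}

Fix $k\geq1$ and write $k=1+\epsilon+2j$ with $\epsilon\in\{0,1\}$ and $j\geq0$.
After shrinking $W_0$ and $C'$ slightly, we can find $j$ balls in $W$ such that all $j+2$ submanifolds are disjoint.
Diffeomorphisms with disjoint supports commute, so we get a map
\[
B\Diff_\del(W_0)\times B\Diff_\del(C')^{\epsilon}\times B\Diff_\del(D^4)^j\to B\Diff_\del(W).
\]
Take the loop $f_n$ in the first factor, the loop $f'$ in the second if $\epsilon=1$, and the sphere $w$ in each remaining factor.
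This gives a map
\[
F_n\colon S^1\times(S^1)^\epsilon\times(S^2)^j\to B\Diff_\del(W).
\]
Let $z_n\in H_k(B\Diff_\del(W);\Q)$ be the image of the fundamental class.

Write $\alpha,\beta,y_1,\dots,y_j$ for the cohomology generators of the factors, with $\beta=0$ if $\epsilon=0$.
For $m\in I$ we have
\[
F_n^*u_m=u_m(f_n)\alpha,\qquad
F_n^*v=v(f_n)\alpha+v(f')\beta,\qquad
F_n^*\zeta=y_1+\dots+y_j+c\,\alpha\beta
\]
for some $c\in\Q$.
Since $\alpha^2=0$, it follows that
\[
\langle u_m\,v^\epsilon\zeta^j,z_n\rangle=j!\,v(f')^\epsilon\,u_m(f_n).
\]
By \eqref{eq:triangular}, the matrix of these numbers for $m,n\in I$ is triangular, and its diagonal entries are non-zero.
Thus the classes $z_n$ with $n\in I$ are linearly independent.

Every boundary-fixing homeomorphism of a compact contractible $4$-manifold is topologically isotopic to the identity relative to the boundary (see \cite{OP}).
So the loop $f_n$ is null-homotopic in $B\Homeo_\del(W_0)$.
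Up to homotopy, the composite of $F_n$ with the map to $B\Homeo_\del(W)$ therefore factors through $(S^1)^\epsilon\times(S^2)^j$, which has dimension $k-1$.
Hence $z_n$ vanishes in $H_k(B\Homeo_\del(W);\Q)$.

Finally, let $V$ be any of the manifolds that Theorem~\ref{thm:retract} provides for $W$.
Neither $W$ nor $V$ depends on $k$.
The classes $z_n$ with $n\in I$ remain linearly independent in $H_k(B\Diff(V);\Q)$.
They lie in $\mathcal{E}_k(V)$, because the map $B\Diff_\del(W)\to B\Homeo(V)$ factors through $B\Homeo_\del(W)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
Let $W$ be as in the preceding proof, and take $V$ from Theorem~\ref{thm:rigid}.
The group $\pi_0(\Diff(V))$ retracts onto $\pi_0(\Diff_\del(W))$, which surjects onto a copy of $\Z^\infty$ by the homomorphisms $u_n$.

Every homeomorphism of the $3$-manifold $\del V$ is isotopic to a diffeomorphism, and hence to the identity.
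So $\pi_0(\Homeo_\del(V))$ surjects onto $\pi_0(\Homeo(V))$.
Since $V$ is simply connected with connected boundary, Orson--Powell \cite{OP} show that an element of $\pi_0(\Homeo_\del(V))$ is determined by its variation $H_2(V,\del V)\to H_2(V)$.
When the intersection form is zero, the variation is skew-symmetric.
As $H_2(V)\cong\Z$, it vanishes.
\end{proof}

\begin{rem}
\label{rem:limits}
The class $\zeta$ comes from an embedding in a homotopy ball, so our argument does not give a closed manifold satisfying the conclusion of Theorem~\ref{thm:all}.
The infinite rank comes from the homology class $[T_2]$, so it does not give a contractible one either.
We do not know whether closed simply connected or contractible examples exist.
\end{rem}

\end{document}
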